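\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{acor}[subsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{aremark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bT}{\mathbf T}
\newcommand{\bG}{\boldsymbol\Gamma}
\newcommand{\sH}{\mathsf H}
\newcommand{\rb}{\overline\rho}
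\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Cohomology of unitary Shimura varieties without genericity]
{On the cohomology of non-compact unitary Shimura varieties
without a genericity hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degrees in which a system of mod $\ell$ Hecke eigenvalues occurs in
the cohomology of a Shimura variety for $\mathrm U(n,n)$, in terms of the global
decomposition of its Galois representation. There is no local genericity
hypothesis, and all Eisenstein systems are allowed. If $\ell>2n+1$ is unramified
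in the CM field $F$, the bound is the torsion analogue of the one given by
Arthur's $\SL_2$. In particular, nothing occurs below the middle degree unless
the Galois representation contains some $\sigma\oplus\sigma(1)$. For the
remaining $\ell$ the same holds with the representation restricted to
$F(\zeta_\ell)$.

The proof deforms a class of lowest degree at Taylor--Wiles primes, without
raising its degree, until its Frobenius eigenvalues are as generic as the global
decomposition permits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the range of degrees in which a system of mod $\ell$ Hecke
eigenvalues can occur in the cohomology of a quasi-split unitary Shimura variety.
We start with the background.

In characteristic zero this range is governed by a global invariant, the $\SL_2$
of the Arthur parameter \cite{Art89}. For torsion classes, Caraiani and Scholze
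\cite[Theorem 1.1]{CS24}, following their work \cite{CS17} on the compact case,
proved vanishing below the middle degree under three assumptions on the CM field
$F$ and the Galois representation $\rb_\m$:
\begin{enumerate}
\item[(i)] $F$ is not imaginary quadratic;
\item[(ii)] $\rb_\m$ has at most two irreducible constituents;
\item[(iii)] for some $p\ne\ell$ totally split in $F$, and every $v\mid p$,
$\rb_\m$ is unramified at $v$ and no two of its Frobenius eigenvalues have
ratio $p$.
\end{enumerate}
The local-global compatibility and automorphy lifting theorems of \cite{ACC} rest
on this result, and inherit (iii) from it.

Koshikawa \cite{Kos21} removed (i) and (ii). Hamann--Lee \cite{HL} and Yang--Zhu
\cite{YZ} allow non-split $p$ and much more general Shimura varieties, and
Caraiani--Hamann--Zhang \cite{CHZ} treat intersection cohomology.
A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} exhibit a Hecke operator at $p$ that
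kills the cohomology below the middle degree. For non-generic parameters at $p$,
Koshikawa--Shin \cite{KS} conjecture a vanishing range, and there are results of
Boyer \cite{Boy19a} for Harris--Taylor varieties and of Caraiani--Tamiozzo
\cite{CT} for Hilbert modular varieties. All of these test $\rb_\m$ at one
rational prime. The results known to us that use only a global hypothesis on
$\rb_\m$, with no generic prime, concern compact unitary Shimura varieties
\cite{EG,Kos19,Boy19b}.

Here we dispense with (i), (ii) and (iii), and obtain a vanishing range for every
$\m$.

\subsubsection{Locally symmetric spaces}
The setting is that of \cite{CS24}. Let $F$ be a CM field containing an imaginary
quadratic field $F_0$, with maximal totally real subfield $F^+$ of degree $f$. Let
$G/\Z$ be the unitary group of a self-dual lattice in the split skew-hermitian
space $F^{2n}$, so that $G_{\mathbb R}=\mathrm U(n,n)^f$. For a neat compact open
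subgroup $K=\prod_pK_p$ of $G(\A_f)$, the locally symmetric space $X_K$ is a
complex manifold of dimension $d=fn^2$.

Fix a prime $\ell$, and put $k=\overline\F_\ell$ and $N=2n$. We write $\Gamma_E$
for the absolute Galois group of a number field $E$, $\epsilon$ for the mod $\ell$
cyclotomic character, and $\sigma(j)=\sigma\otimes\epsilon^j$. Frobenius elements
are geometric. Let $S$ be a finite set of primes containing $\ell$, the primes
ramified in $F$ and those with $K_p\neq G(\Z_p)$. Let $\mathbb T^S$ be the tensor
product of the spherical Hecke algebras at the primes outside $S$ that split in
$F_0$. Let $\m\subset\mathbb T^S$ be a maximal ideal in the support of
$H^*(X_K,\F_\ell)$ or $H^*_c(X_K,\F_\ell)$, and embed its residue field in $k$. By
\cite{Sch15,ACC} there is a semisimple $\rb_\m:\Gamma_F\to\GL_N(k)$ such that, for
$v$ above these primes, $\rb_\m(\Frob_v)$ has characteristic polynomial
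\begin{equation}\label{eq:hecke}
\sum_{j=0}^N(-1)^jq_v^{j(j-1)/2}T_{j,v}X^{N-j}\bmod\m .
\end{equation}

For a semisimple $k$-representation $\rb$ of $\Gamma_E$, define
\[
a(\rb)=\max\sum_j\dim(\sigma_j)\Big\lfloor\frac{m_j^2}4\Big\rfloor,
\]
the maximum being taken over all decompositions
\[
\rb\cong\bigoplus_j\big(\sigma_j\oplus\sigma_j(1)\oplus\dots\oplus
\sigma_j(m_j-1)\big).
\]
Thus $a(\rb)=0$ exactly when $\rb$ contains no $\sigma\oplus\sigma(1)$ with
$\sigma\ne0$.

\begin{theorem}\label{thm:main}
Let $E=F(\zeta_\ell)$, or let $E=F$ if $\ell>2n+1$ and $\ell$ is unramified in
$F$. Put $a=a(\rb_\m|_{\Gamma_E})$. Then
\begin{enumerate}
\item $H^i(X_K,\F_\ell)_\m=0$ for $i<d-fa$;
\item $H^i_c(X_K,\F_\ell)_\m=0$ for $i>d+fa$.
\end{enumerate}
\end{theorem}

The case $a=0$ reads as follows.

\begin{acor}\label{cor:main}
The groups $H^i(X_K,\F_\ell)_\m$ for $i<d$ and $H^i_c(X_K,\F_\ell)_\m$ for $i>d$
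vanish in each of the following cases.
\begin{enumerate}
\item The restriction of $\rb_\m$ to $\Gamma_{F(\zeta_\ell)}$ is multiplicity
free.
\item The prime $\ell>2n+1$ is unramified in $F$, and $\rb_\m$ contains no
$\sigma\oplus\sigma(1)$ with $\sigma\ne0$.
\end{enumerate}
\end{acor}

\begin{aremark}
By Clifford theory, case (1) covers every irreducible $\rb_\m$, for all $F$ and
$\ell$. The boundary then has no cohomology at $\m$ \cite[Remark 1.6]{CS24}, so
$H^*(X_K,\Z_\ell)_\m$ is torsion-free and lives in degree $d$. Case (1) also covers
a sum of two irreducible representations that are not Tate twists of one another,
which is the shape arising from $\GL_n/F$ in \cite{ACC}.
\end{aremark}

\begin{aremark}
The hypothesis on $\rb_\m$ in case (2) holds as soon as it holds for the
semisimplified restriction to one decomposition group. The place may be of any
degree, may be ramified for $\rb_\m$, and may divide $\ell$. The corollary also
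applies when no Frobenius element is generic. For instance, let $\ell$ be odd and
let $\eta_1,\eta_2$ be quadratic characters that remain independent on
$\Gamma_{F(\zeta_\ell)}$. In the representation
$1\oplus\eta_1(1)\oplus\eta_2(1)\oplus\eta_1\eta_2(1)$, every $g\in\Gamma_F$ has
two eigenvalues with ratio $\epsilon(g)$. So (iii) fails for any $\rb_\m$
containing a twist of it, although this summand is multiplicity free on
$\Gamma_{F(\zeta_\ell)}$.
\end{aremark}

\begin{aremark}
The sum $\sum_j\dim(\sigma_j)\lfloor m_j^2/4\rfloor$ is the highest weight of
$\SL_2$ on the $n$-th exterior power of
$\bigoplus_j\sigma_j\boxtimes\mathrm{Sym}^{m_j-1}$. For $E=F$ the range in
Theorem~\ref{thm:main} is therefore the one that Arthur's $\SL_2$ imposes on
$L^2$-cohomology. It is attained by $H^0$, where $a=n^2$; we do not claim that it
is attained for every $\m$. The next largest possible value of $a$ is $n^2-n$.
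Hence if $\m$ occurs in $H^i(X_K,\F_\ell)$ with $i$ less than the real rank $fn$,
then $\rb_\m|_{\Gamma_E}=\chi\oplus\chi(1)\oplus\dots\oplus\chi(2n-1)$ for a
character $\chi$.
\end{aremark}

\begin{aremark}
We expect Theorem~\ref{thm:main} to hold with $E=F$ for all $\ell$, but do not
prove this. The proof gives it when $\zeta_\ell\in F$, in particular for $\ell=2$,
and when $[\widetilde F(\zeta_\ell):\widetilde F]=[F(\zeta_\ell):F]>2n$, where
$\widetilde F$ is the Galois closure of $F$ over $\Q$. For given $F$ and $n$ this
leaves finitely many $\ell$. For those we have the bound with $E=F(\zeta_\ell)$ and
Theorem~\ref{thm:sat} below.
\end{aremark}

\subsubsection{Taylor--Wiles primes}
Theorem~\ref{thm:main} comes from a statement valid for all $F$ and $\ell$. Let
$\cA$ be the $k$-variety of monic polynomials of degree $N$ with invertible
constant term, and let $q\in\F_\ell^\times$. A \emph{string} of length $m$ is a
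multiset $\{\alpha,q\alpha,\dots,q^{m-1}\alpha\}$. For a geometric point $P$ of
$\cA$, let $a_q(P)$ be the maximum of $\sum_j\lfloor m_j^2/4\rfloor$ over all
partitions of the roots of $P$ into strings, of lengths $m_j$. Then
$a_q=a_{q^{-1}}$. The set $\{a_q\ge r\}$ is closed in $\cA$, since it is the image
of a closed set under the finite map $\mathbb G_m^N\to\cA$. We apply $a_q$ to a
matrix through its characteristic polynomial.

For a semisimple $\rb:\Gamma_F\to\GL_N(k)$, let $\cN(\rb)\subset\GL_N(k)$ be the
group generated by the tori $k[\gamma]^\times$, where $\gamma$ runs over the
elements of $\rb(\Gamma_{F(\zeta_\ell)})$ of order prime to $\ell$. It is closed
and connected. Fix representatives $\tau_1,\dots,\tau_f$ of
$\Gamma_F\backslash\Gamma_{F_0}$, and for $g\in\Gamma_{\widetilde F}$ put
$g_t=\tau_tg\tau_t^{-1}$.

\begin{theorem}\label{thm:sat}
If $H^i(X_K,\F_\ell)_\m\ne0$, then for all $g\in\Gamma_{\widetilde F}$ and all
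$x_1,\dots,x_f\in\cN(\rb_\m)$,
\[
d-i\le\sum_{t=1}^fa_{\epsilon(g)}\big(\rb_\m(g_t)\,x_t\big).
\]
\end{theorem}

Taking $x_t=1$, and for $g$ a Frobenius element at a prime as in (iii), one
recovers \cite[Theorem 1.1]{CS24} without (i) and (ii). The gain is the freedom to
move the Frobenius elements by the algebraic group $\cN(\rb_\m)$.

Here is the idea. Let $\Pi$ be the lowest cohomology group at infinite level in
which $\rb_\m$ occurs. Then $h=\dim H^1(K,\Pi)$ is finite. Adding any number of
Taylor--Wiles primes produces a module over the ring of diamond operators whose
dual has at most $h$ relations. Once there are more than $h$ diamond operators,
Krull's height theorem forces one of them to act with large order. In the limit we
obtain a deformation of $\rb_\m$, still occurring in the same degree, whose
monodromy group contains lifts of the tori $k[\gamma]^\times$. We then apply a
local vanishing theorem to the deformation. This requires annihilators of the
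cohomology that do not depend on the auxiliary prime, and we obtain them from the
semiperversity theorem of \cite{CS24}. No Selmer group has to be controlled, so
there is no hypothesis on the image of $\rb_\m$.

Several ingredients have precedents. Taylor--Wiles primes attached to one
eigenvalue of arbitrary multiplicity are due to Thorne \cite{Tho12}, bounding
codimension by the size of a presentation is in the spirit of Calegari--Geraghty
\cite{CG}, and patching with ultrafilters is due to Scholze \cite{Sch18}.
Replacing generic vanishing by an annihilation statement is an idea of
\cite{AHTW}; the operator found there is zero mod $\ell$ when $\ell$ divides
$\#\GL_N(\F_p)$, a case we need.

\subsubsection{Organization}
Section~\ref{sec:prelim} sets up Hecke operators and Galois representations at
infinite level, and reduces Theorem~\ref{thm:main} to the later sections.
Section~\ref{sec:HT} contains the geometry: it shows that certain degenerate
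Whittaker quotients of the cohomology vanish. Section~\ref{sec:iwahori} converts
this into annihilators independent of $p$. Theorem~\ref{thm:sat} is proved in
Section~\ref{sec:TW}, and the group $\cN(\rb)$ is analyzed in
Section~\ref{sec:group}.

\section{Cohomology at infinite level}\label{sec:prelim}

\subsection{The Bernstein centre}
Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$ containing the
square roots of all elements of $\Z_\ell^\times$, with a map $\cO\to k$. Let $L$ be
a $p$-adic field with $p\ne\ell$, and $w$ an element of its Weil group $W_L$. By
\cite{HM}, or \cite[\S IX.7]{FS}, there is a monic polynomial $P_w$ of degree $m$
over the centre of the category of smooth $\cO[\GL_m(L)]$-modules, whose value on
an irreducible $\overline\Q_\ell$-representation $\pi$ is the characteristic
polynomial of $w$ on $\mathrm{rec}(\pi\otimes|\det|^{(1-m)/2})$. Write
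$P\langle u\rangle=u^{\deg P}P(X/u)$.
\begin{enumerate}
\item[(Z1)] If $\phi$ is a Frobenius element, $P_\phi$ acts on spherical vectors
as the Hecke polynomial in \eqref{eq:hecke}. It acts on Iwahori-fixed vectors as
$\prod_j(X-\vartheta_j)$, where the $\vartheta_j$ are Bernstein's commuting
generators, suitably normalized.
\item[(Z2)] On the unnormalized Jacquet module for the upper triangular parabolic
with Levi $\GL_{m-b}\times\GL_b$, we have
$P_w=P'_w\langle|w|^{-b}\rangle P''_w$, where $P'_w$ and $P''_w$ belong to the two
factors.
\item[(Z3)] If $\iota$ lies in the inertia group, then
$P_{w\iota}=P_w\langle u\rangle$ on $\SL_m(\cO_L)$-fixed vectors, where $u$ is the
action of an element of $\GL_m(\cO_L)$ of determinant $\mathrm{Art}^{-1}(\iota)$.
\end{enumerate}
Every smooth module is a quotient of an $\ell$-torsion-free one, so these
identities can be checked over $\overline\Q_\ell$, where they are standard. On an
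irreducible $k$-representation the $P_w$ record the supercuspidal support, through
the semisimple correspondence of \cite{Vig01}.

\subsection{Determinants}
If $v\nmid\ell$ is a place of $F$ whose residue characteristic splits in $F_0$,
then $\GL_N(F_v)$ is a direct factor of $G(\A_f)$. Let $\bT$ be the polynomial
$\cO$-algebra on the coefficients of the polynomials $P_{v,w}$, for all such $v$
and all $w\in W_{F_v}$. It acts $G(\A_f)$-equivariantly on
\[
\sH^i=\varinjlim_KH^i(X_K,k).
\]
It also maps to the centre of the Hecke algebra of each level $K$. For neat $K$ the
Hochschild--Serre spectral sequence
\begin{equation}\label{eq:HS}
H^a(K,\sH^b)\Rightarrow H^{a+b}(X_K,k)
\end{equation}
is $\bT$-equivariant, because the centre of a category acts in the same way
through both arguments of $R\Hom(\cInd_K^{G(\A_f)}k,-)$.

We use determinants in the sense of Chenevier \cite{Che14}. The next statement is a
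known consequence of Scholze's construction; compare \cite[\S3]{ACC} and
\cite{Hev}.

\begin{prop}\label{prop:det}
Let $M\subset\sH^i$ be a finite-dimensional $\bT$-stable subspace, and $\bT(M)$ the
image of $\bT$ in $\End(M)$. There are an ideal $J\subset\bT(M)$ with $J^{2d+1}=0$
and an $N$-dimensional determinant $D$ on a finite quotient of $\Gamma_F$, with
values in $\bT(M)/J$, such that $D(X-w)=P_{v,w}$ for all $v$ and $w$ as above.
\end{prop}

\begin{proof}
It suffices to treat $H^i(X_K,k)$ for $K=K^\ell K_\ell$ a small principal
congruence subgroup. Put
$\widetilde H^b_c=\varinjlim_{K'_\ell}H^b_c(X_{K^\ell K'_\ell},k)$. By
\cite[Theorem 4.3.1]{Sch15}, for each finite subset of $\widetilde H^b_c$ there is
a finite sum of spaces of holomorphic cusp forms, of tame level $K^\ell$ and of
weights as large as we like, such that every Hecke operator away from $\ell$
killing this sum kills the subset. The spectral sequence
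$H^a(K_\ell,\widetilde H^b_c)\Rightarrow H_c^{a+b}(X_K,k)$ has $2d+1$ rows.
Now apply Poincar\'e duality and pass to contragredients. We find finitely many
cohomological cuspidal representations $\pi$ of $G$ such that the kernel
$\mathfrak a$ of $\bT\to\prod_\pi\overline\Q_\ell$ satisfies
$\mathfrak a^{2d+1}H^i(X_K,k)=0$.

By \cite[Theorem 2.3.3]{ACC}, each $\pi$ has an $\ell$-adic Galois representation
compatible with the local Langlands correspondence at all the places $v$ in
question. These places have density one. So all characteristic polynomials of the
product of these representations have coefficients in the finite $\cO$-algebra
$\bT/\mathfrak a$, and its determinant descends to this ring
\cite[Corollary 1.14]{Che14}. Take for $J$ the image of $\mathfrak a$, and note
that $\bT(M)$ is finite.
\end{proof}

In particular, the characters of $\bT$ occurring in $\sH^i$ correspond to
semisimple representations $\rb:\Gamma_F\to\GL_N(k)$
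\cite[Theorem 2.12]{Che14}. We write $\sH^i=\bigoplus_{\rb}\sH^i_{\rb}$ for the
decomposition into generalized eigenspaces. By (Z1), \eqref{eq:HS} and the
Chebotarev density theorem,
\begin{equation}\label{eq:occurs}
H^i(X_K,\F_\ell)_\m\ne0\quad\Longrightarrow\quad
\sH^b_{\rb_\m}\ne0\ \text{ for some }b\le i.
\end{equation}

\subsection{The main argument}
Besides Theorem~\ref{thm:sat}, we need the following piece of group theory.

\begin{prop}\label{prop:group}
Let $\rb:\Gamma_F\to\GL_N(k)$ be continuous and semisimple.
\begin{enumerate}
\item There is $x\in\cN(\rb)$ with $a_1(x)\le a(\rb|_{\Gamma_{F(\zeta_\ell)}})$.
\item If $[F(\zeta_\ell):F]>N$ and $g\in\Gamma_F$ is such that $\epsilon(g)$
generates $\epsilon(\Gamma_F)$, there is $x\in\cN(\rb)$ with
$a_{\epsilon(g)}(\rb(g)x)\le a(\rb)$.
\end{enumerate}
\end{prop}

\begin{proof}
See Section~\ref{sec:group}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
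Suppose that $H^i(X_K,\F_\ell)_\m\ne0$. If $E=F(\zeta_\ell)$, apply
Theorem~\ref{thm:sat} with $g=1$ and all $x_t$ as in
Proposition~\ref{prop:group}(1). In the other case $\ell$ is unramified in
$\widetilde F$, so there is $g\in\Gamma_{\widetilde F}$ with $\epsilon(g)$ of order
$\ell-1>N$. Apply Theorem~\ref{thm:sat} with the $x_t$ that
Proposition~\ref{prop:group}(2) attaches to the $g_t$. In both cases $d-i\le fa$,
which is (1).

By Poincar\'e duality, $H^i_c(X_K,\F_\ell)_\m$ is dual to
$H^{2d-i}(X_K,\F_\ell)_{\m^\vee}$, where $\rb_{\m^\vee}$ is a Tate twist of
$\rb_\m^\vee$ \cite[\S2.8]{CS24}. Dualizing and twisting do not change $a$, so (2)
follows from (1).
\end{proof}

\section{Whittaker quotients and the Hodge--Tate period morphism}\label{sec:HT}

\subsection{Statements}
In this section and the next, $p\ne\ell$ is an odd prime totally split in $F$, and
$v_1,\dots,v_f$ are the places of $F$ above one of the two places of $F_0$ over
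$p$, in any order. They identify $G_{\Z_p}$ with $\GL_N^f$. Let
$K_m\subset G(\Z_p)$ be the principal congruence subgroup of level $p^m$, and fix a
character $\psi:\Q_p\to k^\times$ with kernel $p\Z_p$. For $Y\in M_N(\Z)^f$ and
$m\ge1$, define a character of $K_m/K_{m+1}$ by
\[
\chi_{Y,m}(g)=\psi\big(p^{-m}\tr(Y(g-1))\big),
\]
the trace being summed over the $f$ factors. Let $\Fl=\mathrm{Gr}(n,N)^f$, and let
$Z_Y\subset\Fl_{\overline\F_p}$ be the closed set of tuples of subspaces stable
under $Y$.

\begin{thm}\label{thm:types}
Let $K^p\subset G(\A_f^p)$ be a principal congruence subgroup of level at least
$3$, and let $i<d-\dim Z_Y$. For all large $m$, the character $\chi_{Y,m}$ does not
occur in $\varinjlim_{K_p}H^i(X_{K^pK_p},k)$.
\end{thm}

Let $B=TU\subset\GL_N(\Q_p)$ be the upper triangular Borel subgroup. For an ordered
partition $\lambda$ of $N$, let $Y_\lambda$ be the nilpotent matrix with
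$\tr(Y_\lambda x)=\sum x_{j,j+1}$, summed over those $j$ for which $j$ and $j+1$
lie in the same block of $\lambda$. Put
$\psi_\lambda(u)=\psi(\tr(Y_\lambda(u-1)))$, and let $\Wh_\lambda$ be the exact
functor of $(U,\psi_\lambda)$-coinvariants. Finally put
$r(\lambda)=\sum_j\lfloor m_j^2/4\rfloor$, where $(m_j)$ is the partition conjugate
to $\lambda$.

\begin{thm}\label{thm:whittaker}
If $i<d-\sum_tr(\lambda_t)$, then $\Wh_{\lambda_1}\cdots\Wh_{\lambda_f}\sH^i=0$,
where $\Wh_{\lambda_t}$ is taken at $v_t$.
\end{thm}

\subsection{Semiperversity}
Fix $K^p$ as in Theorem~\ref{thm:types}, an isomorphism
$\mathbb C\cong\mathbb C_p$, and a compatible system of primitive $p$-power roots
of unity, which we use to drop Tate twists. Let $\cS_0$ be the good reduction
locus, as an adic space over $\mathbb C_p$, of the PEL Shimura variety of
\cite[\S2.1]{CS24} with the corresponding principal level. Its universal abelian
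scheme $A$ gives $p$-divisible groups $\cX_t=A[v_t^\infty]$ of height $N$ and
dimension $n$. Let $\cS_m\to\cS_0$ be the $G(\Z/p^m)$-torsor of bases of the
$\cX_t[p^m]$, and $\cS_\infty=\varprojlim\cS_m$. The infinite-level good reduction
locus of \cite{CS24} is $\cS_\infty\times\Z_p^\times$, the second factor recording
the similitude. By \cite[Lemma 2.1.1, Propositions 2.1.6 and 2.6.4]{CS24}, the
representation in Theorem~\ref{thm:types} is a $G(\Z_p)$-equivariant direct summand
of $H^i(\cS_\infty,k)$.

The Hodge--Tate filtrations of the $\cX_t$ define
$\pi_\HT:\cS_\infty\to\Fl^{\mathrm{ad}}_{\mathbb C_p}$. Let
$\mathrm{sp}:|\cS_\infty|\to|\Fl_{\overline\F_p}|$ be its composite with
specialization. It is invariant under $K_1$.

\begin{prop}\label{prop:inj}
Let $Z\subset\Fl_{\overline\F_p}$ be closed, and let
$\mathcal W\subset\cS_\infty$ be the quasicompact open complement of
$\mathrm{sp}^{-1}(Z)$. Then $H^i(\cS_\infty,k)\to H^i(\mathcal W,k)$ is injective
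for $i<d-\dim Z$.
\end{prop}

\begin{proof}
Let $\mathcal F=R\Psi R\pi_{\HT*}k$ be the complex of nearby cycles on
$\Fl_{\overline\F_p}$. We claim that $\mathcal F\in{}^pD^{\ge d}$. This is
\cite[Theorem 4.6.1]{CS24}. That theorem is stated for a cofinal family of
affinoids $\mathrm{Spa}(R)$ \'etale over the flag variety, with formal models
$\mathrm{Spf}(R^\circ)$. Its proof applies to every affinoid whose preimage in
Scholze's minimal compactification is affinoid perfectoid and comes from an
affinoid at finite level. By \cite[Theorem 4.1.1]{Sch15}, this holds for the
intersections of $\Fl^{\mathrm{ad}}_{\mathbb C_p}$ with the standard affinoids of
the Lagrangian Grassmannian, on which a given Pl\"ucker coordinate has maximal
absolute value. Their formal models form an open cover of the $p$-adic completion
of $\Fl_{\cO_{\mathbb C_p}}$, and the claim is local.

The $!$-restriction of $\mathcal F$ to $Z$ thus lies in ${}^pD^{\ge d}$, and hence
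in $D^{\ge d-\dim Z}$. So $H^i_Z(\Fl_{\overline\F_p},\mathcal F)=0$ for
$i<d-\dim Z$, and this group surjects onto the kernel in question.
\end{proof}

\subsection{Monodromy on small discs}
Let $C/\mathbb C_p$ be complete and algebraically closed, $\zeta\in C$ our $p$-th
root of unity, and $\eta=(\zeta-1)^p$. Let $\cX$ be a $p$-divisible group over
$\cO_C\langle s\rangle$ with fibre $\cX_0$ at $s=0$. We have the Hodge--Tate maps
$\HT:T_p\cX_0\to\omega_{\cX_0^\vee}$ and $\HT:T_p\cX_0^\vee\to\omega_{\cX_0}$, and
the Kodaira--Spencer class $\kappa:\omega_{\cX_0^\vee}\to\Lie\cX_0$ of
$\partial/\partial s$. Define $\Theta\in\End(T_p\cX_0\otimes\cO_C)$ by
\begin{equation}\label{eq:sen}
\langle e',\Theta e\rangle=\langle\HT(e'),\kappa\,\HT(e)\rangle,
\qquad e\in T_p\cX_0,\quad e'\in T_p\cX_0^\vee .
\end{equation}
This is the geometric Sen operator, cf.~\cite{Pan22}.

\begin{lem}\label{lem:disc}
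Suppose that $\Theta=p^c\theta$ with $c\in\Z_{\ge0}$ and $\theta$ integral, and let
$m\ge2c+4$. On the disc $s=p^{m-c}\eta z$, $|z|\le1$, the monodromy of $T_p\cX$ has
the form $g\mapsto1+p^m\beta(g)$ with $\beta(g)\in\End(T_p\cX_0)$. Up to a
universal sign, $g\mapsto\zeta^{\langle e',\beta(g)e\rangle}$ is the Kummer
character of $\exp(\eta z\langle e',\theta e\rangle)$.
\end{lem}

\begin{proof}
We ignore universal signs. Put $R=\cO_C\langle z\rangle$ and
$\mathfrak b=p^{m-2c}R$. As $s\in\mathfrak b$, we have $\cX=\cX_0$ over
$R/\mathfrak b$. Write $e=(e_j)_j$ with $e_j\in\cX_0[p^j](\cO_C)$.

The point $e_{m+1}$ has a lift to the universal vector extension of $\cX_0$ whose
$p^{m+1}$-th multiple is $\HT(e)$ \cite[\S3.2]{SW13}. Over $\cO_C[s]/s^2$ the
universal vector extensions of $\cX$ and $\cX_0$ are canonically isomorphic, and
the projection to $\cX$ restricts to $s\kappa$ on $\omega_{\cX_0^\vee}$
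\cite[Chapters IV, V]{Mes72}. So $e_{m+1}$ has a lift
$x\in\cX(\cO_C[s]/s^2)$ with $p^{m+1}x=s\kappa\,\HT(e)$. By formal smoothness lift
$x$ to $\cO_C[[s]]$, and then map it to $\cX(R)$. The element
$\xi=p^{-m}\log(p^{m+1}x)$ of $\Lie\cX_R$ satisfies
\[
\xi\equiv p^{-c}\eta z\,\kappa\,\HT(e)\pmod{\mathfrak b}.
\]
The $\cO_C$-span of the $\HT(e')$ contains $(\zeta-1)\omega_{\cX_0}$
\cite[Th\'eor\`eme II.1.1]{FGL}. Since $\theta$ is integral, this gives
$\xi\in p\Lie\cX_R$. Hence $y=\exp(\xi)\in\cX(R)$ is defined, and
$p^my=p^{m+1}x$.

Let $R'$ be the ring of power-bounded functions on a sufficiently large connected
finite \'etale Galois cover of the disc, with a base point above $z=0$. Choose
$w\in\cX(R')$ with $pw=y$ and vanishing at the base point. Then $x-w$ is the
section of $\cX[p^{m+1}]$ through $e_{m+1}$. Its multiple $p(x-w)=px-y$ is defined
over $R$, which proves the first assertion. Moreover
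$p^m(x-w)\equiv e_1\bmod\mathfrak b$. Thus, for each $e$, the section of $\cX[p]$
through $e_1$ reduces to $e_1$ modulo $\mathfrak b$. The section through
$(\beta(g)e)_1$ is $w-g(w)$.

View $e'$ as a map $\cX_0\to\mu_{p^\infty}$, with derivative $\HT(e')$, and let
$u\in R'^\times$ lift $e'(w\bmod\mathfrak b)$. Modulo $\mathfrak b$ we have
\[
u^p\equiv\exp(\eta z\langle e',\theta e\rangle),\qquad
u/g(u)\equiv\zeta^{\langle e',\beta(g)e\rangle}.
\]
Let $u_0\in R'$ be an exact $p$-th root of $\exp(\eta z\langle e',\theta e\rangle)$.
Then $(u/u_0)^p\equiv1\bmod p^4$. By connectedness, $u/u_0$ is congruent modulo
$p^3$ to a constant $p$-th root of unity. The roots of unity $u_0/g(u_0)$ and
$\zeta^{\langle e',\beta(g)e\rangle}$ are therefore congruent modulo $p^3$, and so
equal.
\end{proof}

\subsection{Vanishing away from $Z_Y$}
The translation argument below is modelled on the ramification theory of
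Abbes--Saito \cite{AS}.

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Let $\mathcal W$ be the complement of $\mathrm{sp}^{-1}(Z_Y)$. By
Proposition~\ref{prop:inj}, it suffices to show that $\chi_{Y,m}$ does not occur in
$H^*(\mathcal W,k)$ for large $m$.

On $\Fl$, let $\mathfrak u\subset M_N(\cO_\Fl)^f$ be the subbundle of tuples of
endomorphisms that kill the tautological subspaces and have image inside them. The
linear form $\tr(Y\,\cdot\,)$ on $\mathfrak u$ vanishes at a point of
$\Fl_{\overline\F_p}$ exactly when the point lies in $Z_Y$. The Kodaira--Spencer
map identifies the tangent bundle of $\cS_0$ with
$\bigoplus_t\mathcal Hom(\omega_{\cX_t^\vee},\Lie\cX_t)$. So \eqref{eq:sen} defines
an isomorphism $\partial\mapsto\theta(\partial)$ from its pullback to $\cS_\infty$
onto $\pi_\HT^*\mathfrak u$. Near any point of $\mathcal W$ there is thus a section
$\partial$ such that
\begin{equation}\label{eq:unit}
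\theta(\partial)\in M_N(\cO^+)^f,\qquad
\tr(Y\theta(\partial))\in(\cO^+)^\times .
\end{equation}
These conditions survive small perturbations, so $\partial$ may be taken to come
from a finite level. By quasicompactness, $\mathcal W$ is the preimage of a finite
union of affinoids in some $\cS_{m_0}$, $m_0\ge1$, each carrying a vector field
that satisfies \eqref{eq:unit} and each lying over an affine open of the formal
model of $\cS_0$. Their intersections have the same properties.

For $m\ge m_0$, let $\cL$ be the local system on $\cS_{m_0}$ attached to
$\Ind_{K_m}^{K_{m_0}}\chi_{Y,m}^{-1}$. Since $K_m$ is pro-$p$, the cohomology of
$\cL$ computes the $\chi_{Y,m}$-eigenspace. By Mayer--Vietoris we need only prove
that $R\Gamma(\cU,\cL)=0$ for large $m$, for one affinoid $\cU$ with a vector field
$\partial$ as above.

Choose $c\ge1$ such that $p^{c-1}\partial$ preserves $\cO^+(\cU)$. Then
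$\exp(p^cs\partial)$, for $|s|\le1$, is an action of the closed unit disc
$\mathbb B$ on $\cU$. Let $m\ge2c+4$, and consider
\[
\alpha:\mathbb B\times\cU\to\cU,\qquad
(z,x)\mapsto\exp(p^m\eta z\partial)\,x .
\]
This map differs from the projection $\mathrm{pr}$ by an automorphism of
$\mathbb B\times\cU$, and $\mathbb B$ is acyclic. Hence
\[
R\Gamma(\cU,\cL)=R\Gamma(\mathbb B\times\cU,\alpha^*\cL)
=R\Gamma(\cU,R\mathrm{pr}_*\alpha^*\cL).
\]
The sheaves $R^j\mathrm{pr}_*\alpha^*\cL$ are overconvergent, and their stalk at a
rank one geometric point $x\in\cU(C)$ is the cohomology of the fibre $\mathbb B_C$
\cite[\S2.6, \S8.2]{Hub96}.

Lift $x$ to $\cS_\infty$, and apply Lemma~\ref{lem:disc} to the pullbacks of the
$\cX_t$ along $s\mapsto\exp(p^cs\partial)x$. We find that $\alpha^*\cL$ restricts
on $\mathbb B_C$ to a sum of copies of a nontrivial character sheaf of the
$\mu_p$-cover
\[
u_0^p=\exp(\eta bz),\qquad b=\tr(Y\theta(\partial))(x)\in\cO_C^\times .
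\]
As $b$ is a unit, this cover is the closed disc $|u_0-1|\le|\zeta-1|$. It is
acyclic, so the nontrivial character sheaves have no cohomology. Therefore
$R\mathrm{pr}_*\alpha^*\cL=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:whittaker}]
Regard $\overline\F_p^N$ as a module over $\overline\F_p[X]$ through $Y_\lambda$.
Let $M$ be a nilpotent module whose Jordan type is conjugate to $(b_j)$. Then
$\Hom(M,\overline\F_p^N)$ has dimension $\sum b_jm_j$ and $\mathrm{Aut}(M)$ has
dimension $\sum b_j^2$. So the submodules isomorphic to $M$ form a set of dimension
at most $\sum b_j(m_j-b_j)\le r(\lambda)$. For $Y=(Y_{\lambda_t})_t$ we get
$\dim Z_Y\le\sum_tr(\lambda_t)$.

The rest is the argument of Rodier \cite{Rod75} and M{\oe}glin--Waldspurger
\cite{MW87}. Let $x$ be a vector in the representation of
Theorem~\ref{thm:types}. For $m=2j-1$, the formula for $\chi_{Y,m}$ defines a
character of $K_j$. Conjugate $K_j$ and this character by
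$\mathrm{diag}(1,p^m,\dots,p^{(N-1)m})$ in each factor. The resulting group is a
product $U_j\overline B_j$ of an upper unipotent and a lower triangular group. The
character is $\prod_t\psi_{\lambda_t}$ on $U_j$ and is trivial on $\overline B_j$.
As $j$ grows, $\overline B_j$ shrinks to $1$ and so eventually fixes $x$. The
projection of $x$ to the eigenspace of this character is then its twisted average
over $U_j$, which has the same image as $x$ in the Whittaker quotient. For large
$j$ the eigenspace is zero, by Theorem~\ref{thm:types}. Now take the colimit over
$K^p$.
\end{proof}

\section{Annihilators in the Iwahori--Hecke algebra}\label{sec:iwahori}

\subsection{Statements}
The point of the next theorem is that its ideal depends on $p$ only through
$p\bmod\ell$.

\begin{thm}\label{thm:uniform}
For $q\in\F_\ell^\times$ and $r\in\Z$ there is an ideal $I_{q,r}\subset k[\cA^f]$
with the following properties.
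\begin{enumerate}
\item On its zero locus, $\sum_ta_q(P_t)\ge r$.
\item Let $p$ and $v_1,\dots,v_f$ be as in Section~\ref{sec:HT}, with
$p\equiv q\bmod\ell$, and let $\phi_t$ be a Frobenius element at $v_t$. Then
$I_{q,r}$, evaluated at $(P_{v_t,\phi_t})_t$, kills $(\sH^{d-r})^{G(\Z_p)}$.
\end{enumerate}
\end{thm}

Let $I\subset\GL_N(\Q_p)$ be the Iwahori subgroup that is upper triangular mod $p$,
$I^+$ its pro-$p$ radical, and $\cH$ its Hecke algebra over $k$. The algebra $\cH$,
with its basis $T_w$ and its elements $\vartheta_j$, depends only on
$q=p\bmod\ell$. It is finite over the central subalgebra $k[\cA]$ of symmetric
Laurent polynomials in the $\vartheta_j$. For an ordered partition $\lambda$ with
Young subgroup $S_\lambda$, put
\[
\mathsf s_\lambda=\sum_{w\in S_\lambda}(-q)^{-l(w)}T_w .
\]

\begin{prop}\label{prop:sign}\leavevmode
\begin{enumerate}
\item If $\Pi$ is a smooth $k$-representation of $\GL_N(\Q_p)$ with
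$\mathsf s_\lambda\Pi^I\ne0$, then $\Wh_\lambda\Pi\ne0$.
\item If $M$ is a simple $\cH$-module with central character $P\in\cA(k)$, there is
$\lambda$ with $\mathsf s_\lambda M\ne0$ and $r(\lambda)\le a_q(P)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\mathfrak a\subset\cH^{\otimes f}$ be the two-sided ideal generated by the
$\bigotimes_t\mathsf s_{\lambda_t}$ with $\sum_tr(\lambda_t)<r$, and put
$I_{q,r}=\mathfrak a\cap k[\cA^f]$. Apply Proposition~\ref{prop:sign}(1) to one
factor at a time, using the exactness of $\Wh_\lambda$. Together with
Theorem~\ref{thm:whittaker}, this shows that $\mathfrak a$ kills the Iwahori-fixed
vectors of $\sH^{d-r}$. By (Z1) we get (2).

The module $\cH^{\otimes f}/\mathfrak a$ is finite and faithful over
$k[\cA^f]/I_{q,r}$. So every closed point $(P_t)$ of the zero locus is the central
character of a simple module $\bigotimes_tM_t$ killed by $\mathfrak a$. With
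$\lambda_t$ attached to $M_t$ by Proposition~\ref{prop:sign}(2), we obtain
$\sum a_q(P_t)\ge\sum r(\lambda_t)\ge r$. As the condition in (1) is closed, this
proves (1).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sign}}
The formula for $\psi_\lambda$ also defines a character of $I^+$. Let $e_\lambda$
be the projector onto its eigenspace.

\begin{lem}\label{lem:ps}
Let $\tau$ be a smooth representation of $T$ trivial on $T\cap I^+$, and
$\Pi=\Ind_B^{\GL_N(\Q_p)}\tau$. Then $e_\lambda\Pi\to\Wh_\lambda\Pi$ is bijective.
\end{lem}

\begin{proof}
Call $w\in S_N$ relevant if $\psi_\lambda$ is trivial on $U\cap w^{-1}Uw$. The
source is a sum of copies of $\tau$ indexed by the relevant $w$, the copy for $w$
consisting of functions supported on $BwI^+$. The Bruhat filtration of the target
has one graded piece $\tau$ for each relevant $w$, given by integration against
$\psi_\lambda^{-1}$ over the cell $B\backslash BwU$. Now $B\backslash BwI^+$ is the
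set of flags whose reduction mod $p$ lies in the cell of $w$. It meets only the
cells of elements $w'\ge w$, and it meets that of $w$ in
$B\backslash BwU(\Z_p)$. So the map is triangular, and its diagonal entries are
powers of $p$.
\end{proof}

Let $J\supset I$ be the standard parahoric subgroup of type $\lambda$, with pro-$p$
radical $J^+$, and put $\overline U=I^+/J^+$. By the Bruhat decomposition,
$e_\lambda k[J/I]$ is a line. Let $V\subset k[J/I]$ be the subrepresentation that
it generates. Then
\begin{equation}\label{eq:St}
V^{I^+}=k\,\mathsf s_\lambda .
\end{equation}
Indeed, the Steinberg module in $k[J/I]$ is free over $k[\overline U]$ on the
generator $\sum_{w\in S_\lambda}(-1)^{l(w)}wI$ \cite{Ste57}. So it contains $V$,
and its $\overline U$-invariants are spanned by $\mathsf s_\lambda$. On the other
hand, the coefficient of the trivial coset is a nonzero $\overline U$-invariant
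functional on $V$, so $V^{\overline U}\ne0$.

For (1), let $\tau$ be the space of $(T\cap I^+)$-coinvariants of the Jacquet
module $\Pi_U$. The map $\Pi^I\to\tau$ is injective, because a vector in its kernel
is killed by the invertible operator $T_t$ for $t\in T$ sufficiently dominant. Take
$x\in\Pi^I$ with $\mathsf s_\lambda x\ne0$. The composite
$k[J/I]\to\Pi\to\Ind\tau$ defined by $x$ is nonzero on $\mathsf s_\lambda\in V$,
hence on the generator of $V$. By Lemma~\ref{lem:ps}, the map
$e_\lambda\Pi\to\Wh_\lambda\Ind\tau$ is nonzero. It factors through
$\Wh_\lambda\Pi$.

For (2), put $\mathcal P=k[\GL_N(\Q_p)/I]$, so that $\mathcal P^{I^+}=\cH$. Taking
$I^+$-invariants is exact, so an irreducible quotient $\pi$ of
$\mathcal P\otimes_\cH M$ has $\pi^{I^+}=\pi^I=M$. Then $(\pi^\vee)^I\ne0$. By the
injectivity just used, $\pi^\vee$ embeds in an unramified principal series, and so
$\pi$ is a quotient of one.

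By the classification of irreducible $k$-representations, due to Vign\'eras and
M\'inguez--S\'echerre \cite[\S9]{MS14}, $\pi=Z(\mathfrak n)$ for a multisegment
$\mathfrak n$ whose support is the supercuspidal support of $\pi$. Moreover
$\Wh_\lambda\pi\ne0$, where $\lambda$ is a suitable ordering of the partition
conjugate to the lengths of the segments. Here the segments consist of unramified
characters and divide the roots of $P$ into strings. Hence $r(\lambda)\le a_q(P)$.

Lemma~\ref{lem:ps} now gives $e_\lambda\pi\ne0$. The $J$-representation $\pi^{J^+}$
is a quotient of $\mathcal P^{J^+}$, which is a sum of copies of $k[J/I]$. So for
some $x\in M$ the map $k[J/I]\to\pi$ is nonzero on $V$, and
$\cInd_J^{\GL_N(\Q_p)}V\to\pi$ is surjective. By Mackey's formula and
\eqref{eq:St}, each double coset $IwJ$ supports exactly one line of
$I^+$-invariants in the source. For $w$ of minimal length this line is spanned by
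$T_w\mathsf s_\lambda$. Therefore $M=\cH\mathsf s_\lambda x$, and
$\mathsf s_\lambda M\ne0$.\qed

\section{Deformation at Taylor--Wiles primes}\label{sec:TW}

\subsection{Statements}
We now prove Theorem~\ref{thm:sat}. Write $\rb=\rb_\m$. By \eqref{eq:occurs} we may
replace $i$ by the least integer for which $\Pi=\sH^i_{\rb}$ is nonzero. Then
\eqref{eq:HS} gives, for every neat $K$,
\begin{equation}\label{eq:finite}
\Pi^K\subset H^i(X_K,k),\qquad H^1(K,\Pi)\subset H^{i+1}(X_K,k).
\end{equation}
In particular $\Pi$ is admissible. Fix a neat principal congruence subgroup $K$
with $\Pi^K\ne0$, and put $h=\dim H^1(K,\Pi)$.

Let $\mathcal J$ be the finite set of pairs $j=(\gamma_j,\alpha_j)$, where
$\gamma_j\in\rb(\Gamma_{F(\zeta_\ell)})$ has order prime to $\ell$ and $\alpha_j$
is one of its eigenvalues. Let $\overline e_j$ be the corresponding eigenprojector
and $b_j$ its rank. The elements of $\cN(\rb)$ are the finite products of matrices
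$1+(s-1)\overline e_j$ with $s\in k^\times$.

\begin{prop}\label{prop:TW}
For each $c\ge1$ there are a finite-dimensional local $k$-algebra $R_c$, an element
$u\in R_c$ with residue $1$, a determinant $D_c$ with values in $R_c$ on a finite
quotient of $\Gamma_F$ lifting $\det\rb$, and elements $\phi_j,\iota_j\in\Gamma_F$
for $j\in\mathcal J$, with the following properties.
\begin{enumerate}
\item $(u-1)^m\ne0$ whenever $m(2d+1)<\ell^c$.
\item $\rb(\phi_j)=\gamma_j$, and the commutator of $\phi_j$ and $\iota_j$ lies in
the kernel of $D_c$.
\item $D_c(X-\iota_j)=(X-1)^{N-b_j}(X-u)^{b_j}$. There are monic
$P'_j,P''_j\in R_c[X]$, with $P''_j$ lifting $(X-\alpha_j)^{b_j}$, such that
$D_c(X-\phi_j\iota_j^m)=P'_j\cdot P''_j\langle u^m\rangle$ for all $m\in\Z$.
\item For all $g\in\Gamma_{\widetilde F}$, the ideal $I_{\epsilon(g)^{-1},d-i}$
vanishes at $(D_c(X-g_t))_t$.
\end{enumerate}
\end{prop}

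\subsection{Finite level}

\begin{lem}\label{lem:krull}
Let $\Delta=(\Z/\ell^c)^{h+1}$, with standard generators
$\delta_0,\dots,\delta_h$. Let $M$ be a $k[\Delta]$-module with
$0<\dim M^\Delta<\infty$ and $\dim H^1(\Delta,M)\le h$. Then $M$ is
finite-dimensional, and $(\delta_\nu-1)^{\ell^c-1}M\ne0$ for some $\nu$.
\end{lem}

\begin{proof}
The module $M$ embeds in the injective hull of $M^\Delta$, so it is
finite-dimensional. Write $k[\Delta]=k[[y_0,\dots,y_h]]/(y_\nu^{\ell^c})_\nu$ with
$y_\nu=\delta_\nu-1$. A minimal presentation of $M^\vee$ has at least one generator
and at most $h$ relations. Killing all generators but one, we obtain a quotient
$k[\Delta]/\mathfrak c$ of $M^\vee$, where $\mathfrak c\subset k[[y_0,\dots,y_h]]$
is a proper ideal with at most $h$ generators. If all $y_\nu^{\ell^c-1}$ killed
$M$, we would have
$(y_\nu^{\ell^c-1})_\nu\subset\mathfrak c+(y_\nu^{\ell^c})_\nu$, and so
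$(y_\nu^{\ell^c-1})_\nu\subset\mathfrak c$ by Nakayama's lemma. Then $\mathfrak c$
would have height $h+1$, contrary to Krull's theorem.
\end{proof}

Let $v$ be a place of $F$ with $q_v\equiv1\bmod\ell$, at which $\rb$ is unramified,
with a Frobenius element $\phi_v$ such that $\rb(\phi_v)=\gamma_j$. Let $Q_v$ be
the upper triangular parabolic of $\GL_N(F_v)$ with Levi factor
$L_v=\GL_{N-b_j}(F_v)\times\GL_{b_j}(F_v)$. Let $\Pi'$ be a smooth
$k$-representation of $\GL_N(F_v)$ that is a union of subrepresentations of finite
length, and all of whose irreducible subquotients have semisimple parameter
$\rb|_{W_{F_v}}$. Denote by $\mathsf r_v\Pi'$ the direct summand of its Jacquet
module for $Q_v$ on which $P''_{\phi_v}$ has generalized eigenvalue
$(X-\alpha_j)^{b_j}$.

\begin{lem}\label{lem:block}
The adjunction map $\Pi'\to\Ind_{Q_v}^{\GL_N(F_v)}\mathsf r_v\Pi'$ is an
isomorphism.
\end{lem}

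\begin{proof}
Both sides are exact in $\Pi'$ and commute with filtered colimits, so we may assume
that $\Pi'$ is irreducible. Its supercuspidal support consists of unramified
characters, and distinct ones are unlinked because $q_v=1$ in $k$. By
\cite[Proposition 5.9]{MS14}, $\Pi'$ is induced from $\pi'\otimes\pi''$, where the
support of $\pi''$ consists of all the characters belonging to $\alpha_j$. In the
geometric lemma, only the trivial double coset contributes to $\mathsf r_v\Pi'$.
Hence $\mathsf r_v\Pi'=\pi'\otimes\pi''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:TW}]
The subgroup $\rb(\Gamma_{F(\zeta_{\ell^{c+N}})})$ of $\rb(\Gamma_{F(\zeta_\ell)})$
is normal of $\ell$-power index, so it contains every $\gamma_j$. By Chebotarev,
for $0\le\nu\le h$ and $j\in\mathcal J$ we can choose a place $v=v_{\nu,j}$ of
degree one, with a Frobenius element $\phi_v$, such that
\[
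q_v\equiv1\bmod\ell^{c+N},\qquad\rb(\phi_v)=\gamma_j .
\]
We take the residue characteristics to be distinct, prime to the level of $K$, and
unramified in $F$ and for $\rb$. They split in $F_0$.

Finitely generated admissible representations of $\GL_N(F_v)$ have finite length
\cite[II.5.10]{Vig96}. So we can apply all the functors $\mathsf r_v$ to $\Pi$ in
turn; call the result $\Sigma$. Let $K_L$ be obtained from $K$ by replacing each
$\GL_N(\cO_{F_v})$ by its intersection with $L_v$. The unipotent radicals of the
$Q_v$ have pro-order prime to $\ell$ locally. Hence Lemma~\ref{lem:block}, the
Iwasawa decomposition and Shapiro's lemma give
\[
H^*(K_L,\Sigma)=H^*(K,\Pi).
\]

Choose surjections $\log_v:\cO_{F_v}^\times\to\Z/\ell^c$. Define a surjection
$K_L\to\Delta$ whose $\nu$-th coordinate is the sum over $j$ of
$\log_v\circ\det$, applied to the block $\GL_{b_j}$ at $v=v_{\nu,j}$. Let
$M\subset\Sigma$ be the space of invariants of its kernel. Then $M^\Delta=\Pi^K$,
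and $H^1(\Delta,M)$ injects into $H^1(K,\Pi)$ by inflation. Fix $\nu$ as in
Lemma~\ref{lem:krull}. For $v=v_{\nu,j}$ put $\phi_j=\phi_v$,
$P'_j=P'_{\phi_v}$ and $P''_j=P''_{\phi_v}$, and take $\iota_j$ in the inertia
group at $v$ with $\log_v\mathrm{Art}^{-1}(\iota_j)=1$.

Since $\Sigma$ is a quotient of $\Pi$, the $\bT$-module $M$ is a subquotient of a
finite-dimensional $\bT$-stable $M_0\subset\Pi$. Let $J$ and $D$ be attached to
$M_0$ by Proposition~\ref{prop:det}. Consider the $k$-subalgebra of $\End(M)$
generated by $\bT$, by $\Delta$, and by the coefficients of the $P'_j$ and $P''_j$.
It is commutative, and it is local because each generator has a single eigenvalue.
Let $R_c$ be its quotient by the ideal generated by $J$. Let $D_c$ and $u$ be the
images of $D$ and $\delta_\nu$.

Property (1) follows from $J^{2d+1}=0$ and the choice of $\nu$. Property (3)
follows from (Z2) and (Z3). The same identities show that the characteristic
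polynomial of any element of the inertia group at $v$ divides $(X^{\ell^c}-1)^N$,
hence divides $X^{\ell^{c+N}}-1$. The Cayley--Hamilton identities hold modulo the
kernel of a determinant \cite[\S1]{Che14}. So the image of this inertia group in
$\Gamma_F/\ker D_c$ has exponent dividing $\ell^{c+N}$. It is therefore tame, and
is centralized by $\phi_v$ because $q_v\equiv1\bmod\ell^{c+N}$. This gives (2).

For (4), choose a finite Galois extension of $\Q$ containing
$\widetilde F(\zeta_\ell)$ and the fixed field of $\ker D_c$. By Chebotarev, $g$
agrees on it with a Frobenius element above an odd prime $p\ne\ell$, unramified in
this extension, such that $G(\Z_p)$ fixes $M_0$. Then $p$ is totally split in $F$,
$p\equiv\epsilon(g)^{-1}\bmod\ell$, and the $g_t$ agree with Frobenius elements at
the $f$ places of $F$ above one place of $F_0$. Apply
Theorem~\ref{thm:uniform}(2).
\end{proof}

\subsection{Passage to the limit}

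\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Fix a non-principal ultrafilter on the integers $c\ge1$; ``almost all'' will refer
to it. The ultraproduct of the $R_c$ is a local $k$-algebra in which $u-1$ is not
nilpotent, by Proposition~\ref{prop:TW}(1). Let $R$ be its quotient by a prime
ideal not containing $u-1$, and $\Omega$ an algebraic closure of the fraction field
of $R$. The element $u\in R$ is not a root of unity: otherwise it would lie in $k$,
and would be equal to its residue $1$.

Put $\bG_E=\prod_c\Gamma_E$, with $\Gamma_E$ embedded diagonally. The $D_c$ define
a determinant $D$ on $\bG_F$ with values in $R$, and we have elements
$\phi_j,\iota_j\in\bG_F$ and polynomials $P'_j,P''_j\in R[X]$. The reduction of $D$
modulo the maximal ideal is $\det\rb$, where $\rb$ is extended to $\bG_F$ by taking
its value at almost all $c$. By \cite[Theorem 2.12]{Che14}, $D$ is the determinant
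of a semisimple representation $\rho:\bG_F\to\GL_N(\Omega)$. Let $\cG$ be the
Zariski closure of its image.

The sequences lying in $\ker D_c$ for almost all $c$ form a normal subgroup of
$\bG_F$. It acts unipotently, hence trivially as $\rho$ is semisimple. This has two
consequences: $\rho(\phi_j)$ commutes with $\rho(\iota_j)$, and $\rho(\bG_E)$ has
finite index in $\rho(\bG_F)$ for every finite extension $E/F$.

\emph{Step 1: the tori lift to $\cG^\circ$.}
The polynomials $P'_j$ and $P''_j$ have coprime reductions, so they generate the
unit ideal of $R[X]$. Choose a polynomial congruent to $0$ modulo $P'_j$ and to $1$
modulo $P''_j$, and let $e_j\in R[\bG_F]$ be its value at $\phi_j$. Then
$\rb(e_j)=\overline e_j$, and $\rho(e_j)$ is the projector onto the generalized
eigenspaces of $\rho(\phi_j)$ for the roots of $P''_j$.

By Proposition~\ref{prop:TW}(3), $\rho(\iota_j)$ has eigenvalues $1$ and $u$, with
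multiplicities $N-b_j$ and $b_j$. On the generalized eigenspace for $1$, every
eigenvalue of $\rho(\phi_j)$ is a root of $P'_jP''_j\langle u^m\rangle$ for all
$m$. It is thus a root of $P'_j$, since $u$ has infinite order. Comparing
dimensions, we see that the semisimple part of $\rho(\iota_j)$ is
$1+(u-1)\rho(e_j)$. This element lies in $\cG$ and has infinite order. Hence
\[
1+(s-1)\rho(e_j)\in\cG^\circ\qquad\text{for all }s\in\Omega^\times .
\]

\emph{Step 2: the inequality over $\Omega$.}
Let $g\in\Gamma_{\widetilde F}$ and $q=\epsilon(g)$. We claim that
\begin{equation}\label{eq:generic}
d-i\le\sum_ta_q(\rho(g_t)y_t)
\end{equation}
for all $y_1,\dots,y_f\in\cG^\circ$. Apply Proposition~\ref{prop:TW}(4) and
Theorem~\ref{thm:uniform}(1) to the components of $gg'$, for
$g'\in\bG_{\widetilde F(\zeta_\ell)}$. This gives \eqref{eq:generic} for
$y_t=\rho(\tau_tg'\tau_t^{-1})$. The condition is closed, so it holds on the
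identity component $\mathcal K$ of the Zariski closure of the group of these
tuples. Each projection $\mathcal K\to\cG^\circ$ is surjective, because
$\widetilde F(\zeta_\ell)$ is Galois over $\Q$ and finite over $F$. Each function
$y\mapsto a_q(\rho(g_t)y)$ takes its minimum on a dense open subset of
$\cG^\circ$. As $\mathcal K$ is irreducible, all $f$ minima are attained at a
single point of $\mathcal K$. The claim follows.

\emph{Step 3: specialization.}
Write $x_t\in\cN(\rb)$ as a product of factors $1+(s-1)\overline e_j$ with
$s\in k^\times$, and let $\widetilde x_t\in R[\bG_F]$ be the corresponding product
of the $1+(s-1)e_j$. By Step 1, \eqref{eq:generic} applies to
$y_t=\rho(\widetilde x_t)$. The characteristic polynomial of $\rho(g_t)y_t$ is
$D(X-g_t\widetilde x_t)$. It lies in $\cA(R)$ and reduces to the characteristic
polynomial of $\rb(g_t)x_t$. Since $a_q$ can only increase under specialization,
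the theorem follows.
\end{proof}

\section{The group generated by the tori}\label{sec:group}

\subsection{Statements}
It remains to prove Proposition~\ref{prop:group}. Put $\cN=\cN(\rb)$ and
$H=\rb(\Gamma_{F(\zeta_\ell)})$, and let $H'\subset H$ be generated by the elements
of order prime to $\ell$. Both $H$ and $H'$ are normal in $\rb(\Gamma_F)$, so they
act semisimply, and $H/H'$ is an $\ell$-group. Let $W$ run over the isomorphism
classes of irreducible constituents of $k^N$ as an $H'$-module. The span of $H'$ is
$\prod_W\End(W)$, so
\[
H'\subset\cN\subset\prod_W\GL(W).
\]

\begin{prop}\label{prop:structure}
We have $\cN=\prod_W\cN_W$, where $\cN_W\subset\GL(W)$ is connected reductive and
contains the scalars. The weights on $W$ of a maximal torus $T_W\subset\cN_W$ are
distinct. If $y\in\GL(W)$ normalizes $\cN_W$, then some element of $y\,\cN_W$
centralizes $T_W$.
\end{prop}

\subsection{Brauer induction}

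\begin{proof}[Proof of Proposition~\ref{prop:structure}]
The connected group $\cN$ acts irreducibly on each $W$, so it is reductive. Fix a
maximal torus and a Borel subgroup containing it. We first construct cocharacters
$\nu_W$ of this torus with
\begin{equation}\label{eq:brauer}
\langle\det\nolimits_{W},\nu_W\rangle=1,\qquad
\langle\det\nolimits_{W'},\nu_W\rangle=0\quad(W'\ne W).
\end{equation}
Let $A\subset H'$ be a subgroup of order prime to $\ell$. The closed group
generated by the $k[\gamma]^\times$, $\gamma\in A$, has a Lie algebra containing
$A$. So it is the whole unit group of the span of $A$. Each idempotent
$\varepsilon$ of the group ring $k[A]$ therefore gives a cocharacter
$s\mapsto1+(s-1)\varepsilon$ of $\cN$. Its pairing with $\det_{W'}$ is
$\dim\Hom_{H'}(k[H']\varepsilon,W')$.

By Brauer's theorem \cite[\S17.2]{Ser77}, the Grothendieck group of projective
$k[H']$-modules is generated by modules induced from projective modules of
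elementary subgroups. An elementary group is the product of an $\ell$-group and a
group $A$ of order prime to $\ell$, and its projective modules are induced from
$A$. So the projective cover of $W$ is an integral combination of modules
$k[H']\varepsilon$. Conjugate the corresponding cocharacters into the torus and
form the same combination. This gives \eqref{eq:brauer}. In particular the
characters $\det_W$ are independent. By Schur's lemma, the connected centre of
$\cN$ is then the full group of scalars $\prod_W\mathbb G_m$.

Let $\Phi_i$ be the irreducible components of the root system of $\cN$, of ranks
$r_i$, and let $C_i$ be the quotient of the weight lattice of $\Phi_i$ by its root
lattice. Then $\#C_i\le r_i+1$, with equality only in type $A$. Let $\mu_W$ be the
highest weight of $W$, and write
\[
\mu_W-\frac{\det_W}{\dim W}=\sum_{i\in I(W)}\mu_{W,i},
\]
where $\mu_{W,i}$ is a nonzero weight of $\Phi_i$. Let $c_W\in\prod_iC_i$ be the
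class of this sum. Pairing with $\nu_W$ gives a homomorphism
$\xi_W:\prod_iC_i\to\Q/\Z$. By \eqref{eq:brauer}, it sends $c_W$ to $-1/\dim W$ and
kills $c_{W'}$ for $W'\ne W$. The Weyl orbit of $\mu_{W,i}$ spans a space of
dimension $r_i$ and has sum zero, so it has at least $r_i+1$ elements. Hence
\[
\dim W\le\mathrm{ord}(c_W)\le\prod_{i\in I(W)}\#C_i\le\prod_{i\in I(W)}(r_i+1)
\le\#(\text{Weyl orbit of }\mu_W)\le\dim W,
\]
and equality holds throughout.

It follows that the weights of $W$ are distinct. For $i\in I(W)$, the system
$\Phi_i$ is of type $A$, and $\mu_{W,i}$ is a multiple of the first or the last
fundamental weight. Also $c_W$ generates $\prod_{i\in I(W)}C_i$, so the ranks $r_i$
for $i\in I(W)$ are distinct. The map $\xi_W$ is injective on
$\prod_{i\in I(W)}C_i$ and zero on $\prod_{i\in I(W')}C_i$, so the sets $I(W)$ are
disjoint. Thus each simple factor of $\cN$ acts nontrivially on only one $W$.
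Together with the description of the centre, this gives the product decomposition.

Finally, after multiplying $y$ by an element of $\cN_W$, we may assume that it
normalizes $T_W$ and a Borel subgroup containing it. It then induces an
automorphism of the Dynkin diagram that fixes $\mu_W$. By the previous paragraph
this automorphism is trivial. As $y$ also commutes with the scalars, it centralizes
$T_W$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
Let $\sigma$ be an irreducible $k[H]$-module. If $W$ occurs in $\sigma$, then
$\Hom_{H'}(W,\sigma)$ is an irreducible projective representation of an
$\ell$-group in characteristic $\ell$, so it is a line. Thus $\sigma|_{H'}$ is
multiplicity free, and its length is a power of $\ell$. If $\sigma'$ is also
irreducible and $\Hom_{H'}(\sigma,\sigma')\ne0$, this space has a nonzero vector
fixed by $H/H'$, and $\sigma\cong\sigma'$.

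For (1), write $\rb|_H=\bigoplus_\sigma\sigma^{m_\sigma}$ with distinct irreducible
$\sigma$. By Proposition~\ref{prop:structure}, a general $x\in\prod_WT_W$ has
distinct eigenvalues on $\bigoplus_WW=\bigoplus_\sigma\sigma$. The function
$\lfloor m^2/4\rfloor$ is superadditive, so
\[
a_1(x)=\sum_\sigma\dim(\sigma)\lfloor m_\sigma^2/4\rfloor
\le a(\rb|_{\Gamma_{F(\zeta_\ell)}}).
\]

For (2), put $q=\epsilon(g)$ and let $e>N$ be its order. As $\ell>N$, the
irreducible constituents of $\rb|_H$ remain irreducible on $H'$, and are the $W$.
The element $g$ permutes them. For each orbit $O$, choose $W_O\in O$ and an
irreducible constituent $\sigma_O$ of $\rb$ containing it. The size $c_O$ of $O$
divides $e$. Clifford theory for the cyclic extension $F(\zeta_\ell)/F$ shows that
$\sigma_O|_H=\bigoplus_{W\in O}W$, that every constituent of $\rb$ above $O$ is a
twist $\sigma_O(j)$, and that $\sigma_O(j)\cong\sigma_O$ if and only if $e/c_O$
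divides $j$. Let $n_O(j)$ be the multiplicity of $\sigma_O(j)$ in $\rb$.

Take $x=\prod_Ox_O$ with $x_O\in\cN_{W_O}$. The eigenvalues of $\sigma_O(g)x$ are
all the $c_O$-th roots of the eigenvalues of $\sigma_O(g^{c_O})x_O$ on $W_O$. The
operator $\sigma_O(g^{c_O})$ on $W_O$ normalizes $\cN_{W_O}$. By
Proposition~\ref{prop:structure} we can choose $x_O$ so that
$\sigma_O(g^{c_O})x_O$ is diagonal in a basis of weight vectors, and then multiply
it by a general element of $T_{W_O}$. In this way we arrange that the eigenvalues
of $\sigma_O(g)x$ form $\dim W_O$ cosets $\beta\mu_{c_O}$, and that all these
$\beta$, for all $O$, are distinct modulo $\mu_e=q^\Z$.

For such a $\beta$ attached to $O$, the eigenvalue $\beta q^j$ of $\rb(g)x$ has
multiplicity $n_O(j)$. Since $e>N$, the function $n_O$ has a zero. The translates
of this zero by multiples of $e/c_O$ cut $\Z/e$ into $c_O$ intervals, and each
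string of eigenvalues in $\beta\mu_e$ stays inside one of them. Within one
interval, a partition into strings amounts to a decomposition of
$\bigoplus_{j\bmod e/c_O}\sigma_O(j)^{n_O(j)}$ into sums of consecutive twists.
There are $c_O\dim W_O=\dim\sigma_O$ intervals attached to $O$ in all. Summing over
$O$ gives $a_q(\rb(g)x)\le a(\rb)$.
\end{proof}

\begin{thebibliography}{AHTW26}

\bibitem[ACC+23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm,
B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential
automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem[AHTW26]{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore,
\emph{Local-global compatibility of automorphic Galois representations over CM
fields at $p$}, arXiv:2607.11763.

\bibitem[Art89]{Art89} J.~Arthur, \emph{Unipotent automorphic representations:
conjectures}, Ast\'erisque \textbf{171--172} (1989).

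\bibitem[AS11]{AS} A.~Abbes, T.~Saito, \emph{Ramification and cleanliness},
Tohoku Math. J. \textbf{63} (2011).

\bibitem[Boy19a]{Boy19a} P.~Boyer, \emph{Sur la torsion dans la cohomologie des
vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu
\textbf{18} (2019).

\bibitem[Boy19b]{Boy19b} P.~Boyer, \emph{Galois irreducibility implies cohomology
freeness for KHT Shimura varieties}, arXiv:1903.10999.

\bibitem[CG18]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the
Taylor--Wiles method}, Invent. Math. \textbf{211} (2018).

\bibitem[Che14]{Che14} G.~Chenevier, \emph{The $p$-adic analytic space of
pseudocharacters of a profinite group and pseudorepresentations over arbitrary
rings}, London Math. Soc. Lecture Note Ser. \textbf{414} (2014).

\bibitem[CHZ26]{CHZ} A.~Caraiani, L.~Hamann, M.~Zhang, \emph{Intersection
cohomology of Igusa stacks}, arXiv:2607.25889.

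\bibitem[CS17]{CS17} A.~Caraiani, P.~Scholze, \emph{On the generic part of the
cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186}
(2017).

\bibitem[CS24]{CS24} A.~Caraiani, P.~Scholze, \emph{On the generic part of the
cohomology of non-compact unitary Shimura varieties}, Ann. of Math. \textbf{199}
(2024).

\bibitem[CT23]{CT} A.~Caraiani, M.~Tamiozzo, \emph{On the \'etale cohomology of
Hilbert modular varieties with torsion coefficients}, Compos. Math. \textbf{159}
(2023).

\bibitem[EG15]{EG} M.~Emerton, T.~Gee, \emph{$p$-adic Hodge-theoretic properties
of \'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura
varieties}, Algebra Number Theory \textbf{9} (2015).

\bibitem[FGL08]{FGL} L.~Fargues, A.~Genestier, V.~Lafforgue, \emph{L'isomorphisme
entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. \textbf{262},
Birkh\"auser, 2008.

\bibitem[FS21]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local
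Langlands correspondence}, arXiv:2102.13459.

\bibitem[Hev26]{Hev} B.~Hevesi, \emph{Local-global compatibility at $p\ne\ell$ for
torsion automorphic forms}, arXiv:2606.31698.

\bibitem[HL23]{HL} L.~Hamann, S.~Y.~Lee, \emph{Torsion vanishing for some Shimura
varieties}, arXiv:2309.08705.

\bibitem[HM18]{HM} D.~Helm, G.~Moss, \emph{Converse theorems and the local
Langlands correspondence in families}, Invent. Math. \textbf{214} (2018).

\bibitem[Hub96]{Hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic
varieties and adic spaces}, Vieweg, 1996.

\bibitem[Kos19]{Kos19} T.~Koshikawa, \emph{Vanishing theorems for the mod $p$
cohomology of some simple Shimura varieties}, arXiv:1910.03147.

\bibitem[Kos21]{Kos21} T.~Koshikawa, \emph{On the generic part of the cohomology
of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem[KS25]{KS} T.~Koshikawa, S.~W.~Shin, \emph{On the non-generic part of the
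$L^2$-cohomology of locally symmetric spaces}, preprint.

\bibitem[Mes72]{Mes72} W.~Messing, \emph{The crystals associated to Barsotti--Tate
groups}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

\bibitem[MS14]{MS14} A.~M\'inguez, V.~S\'echerre, \emph{Repr\'esentations lisses
modulo $\ell$ de $\GL_m(D)$}, Duke Math. J. \textbf{163} (2014).

\bibitem[MW87]{MW87} C.~M{\oe}glin, J.-L.~Waldspurger, \emph{Mod\`eles de
Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196}
(1987).

\bibitem[Pan22]{Pan22} L.~Pan, \emph{On locally analytic vectors of the completed
cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[Rod75]{Rod75} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de
repr\'esentations}, Lecture Notes in Math. \textbf{466}, Springer, 1975.

\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally
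symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[Sch18]{Sch18} P.~Scholze, \emph{On the $p$-adic cohomology of the
Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[Ser77]{Ser77} J.-P.~Serre, \emph{Linear representations of finite
groups}, Springer, 1977.

\bibitem[Ste57]{Ste57} R.~Steinberg, \emph{Prime power representations of finite
linear groups II}, Canad. J. Math. \textbf{9} (1957).

\bibitem[SW13]{SW13} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible
groups}, Camb. J. Math. \textbf{1} (2013).

\bibitem[Tho12]{Tho12} J.~Thorne, \emph{On the automorphy of $l$-adic Galois
representations with small residual image}, J. Inst. Math. Jussieu \textbf{11}
(2012).

\bibitem[Vig96]{Vig96} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires
d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Progr. Math. \textbf{137},
Birkh\"auser, 1996.

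\bibitem[Vig01]{Vig01} M.-F.~Vign\'eras, \emph{Correspondance de Langlands
semi-simple pour $\GL(n,F)$ modulo $\ell\ne p$}, Invent. Math. \textbf{144} (2001).

\bibitem[YZ25]{YZ} X.~Yang, X.~Zhu, \emph{On the generic part of the cohomology of
Shimura varieties of abelian type}, arXiv:2505.04329.

\end{thebibliography}

\end{document}
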